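\documentclass[12pt]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\zz}{\mathcal{Z}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Vf}{\widetilde{\mathcal{V}}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Ab}{\mathbf{A}}
\newcommand{\Hc}{\widehat{H}_{\mathrm c}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Bun}{\operatorname{Bun}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Mreg}{M^{\mathrm{reg}}}
\newcommand{\Ex}{{\textstyle\bigwedge^{\bullet}}}
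\newcommand{\lra}{\longrightarrow}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\labelenumi}{(\roman{enumi})}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{remark}[definition]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Rozansky--Witten state spaces from 3-dimensional gauge theories}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The A-twist of a 3-dimensional $\mathcal N=4$ gauge theory is expected to flow to the Rozansky--Witten model on its Coulomb branch.
We prove this for state spaces on closed surfaces of arbitrary genus~$g$, for every connected reductive gauge group and all matter of cotangent type.
More precisely, the cohomology of the stack of gauged vortices on the surface is a coherent sheaf on the Braverman--Finkelberg--Nakajima Coulomb branch, and on the smooth locus it is the bundle $(\bigwedge^\bullet T)^{\otimes g}$ predicted by Rozansky and Witten.
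Examples include free hypermultiplets, monopole moduli spaces, and 3-dimensional mirror symmetry for nonabelian theories in all genera.
\end{abstract}

\tableofcontents

\section{Introduction and summary}
\label{sec:intro}

Rozansky--Witten models were introduced as low-energy descriptions of gauge theories.
A 3-dimensional $\mathcal N=4$ gauge theory has a holomorphic symplectic space of vacua, its Coulomb branch \cite{SW}.
If this space~$X$ is smooth, the topologically A-twisted gauge theory should be equivalent to the twisted sigma model with target~$X$ \cite{RW}.
In particular, its state space on a closed surface of genus~$g$ should be
\begin{equation}
\label{eq:RW}
H^\bullet\Big(X,\big(\Ex T_X\big)^{\otimes g}\Big)\,.
\end{equation}

For $X=T^*\C^n$, the spaces \eqref{eq:RW} were derived from the cobordism hypothesis by Brunner, Carqueville and Roggenkamp \cite{BCR}.
Together with Fragkos they included arbitrary defects in \cite{BCFR}, and they name gauge theories, Coulomb branches and mirror symmetry as the natural next goals.
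On the gauge theory side, Nakajima \cite{Nak} proposed to define state spaces as the cohomology of a moduli stack of bundles with sections on the surface, see also \cite{BFK,SaW}.
For $g=0$ the space \eqref{eq:RW} is the ring of functions on an affine~$X$, and this case of the prediction led to the mathematical definition of Coulomb branches by Braverman, Finkelberg and Nakajima \cite{BFN}.

With that definition in place, \eqref{eq:RW} becomes a prediction for $g>0$ with no freedom left.
It says that an algebra built from the formal disc controls the cohomology of moduli stacks on all curves, although these stacks are singular and their components jump with the complex structure.
Without matter the relevant cohomology is known from \cite{AB}, and examples with matter are analysed in \cite{BFK}.
To our knowledge the prediction has not been proved in general.

\medskip

In the present paper we prove it.
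Let~$G$ be a connected complex reductive group, let~$F$ be a torus of flavour symmetries with Lie algebra~$\ff$, and let~$N$ be a finite-dimensional representation of $G\times F$.
The hypermultiplets take values in $T^*N$.
We assume that some cocharacter of~$F$ acts on~$N$ with weight one, which can always be arranged by adding a mass parameter.
The Coulomb branches~$M_m$ with complex masses $m\in\ff$ are the fibres of a flat family
\begin{equation}
M=\operatorname{Spec}A\lra\ff\,.
\end{equation}
We write $\Mreg$ for the locus where this map is smooth, and $\Omega:=\Omega^1_{M/\ff}$.

Let~$\Sigma$ be a connected smooth projective curve of genus~$g$ with a spin structure $K^{1/2}$, and consider the stack
\begin{equation}
\label{eq:V}
\V:=\Big[\big\{(P,\phi)\;\big|\;P\text{ a $G$-bundle on }\Sigma,\ \phi\in H^0(\Sigma,N_P\otimes K^{1/2})\big\}\big/F\Big]\,.
\end{equation}
The \textsl{state space} $\zz(\Sigma)$ is the equivariant cohomology with compact supports of~$\V$, see Definition~\ref{def:Z}.
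Our main result (proved in Section~\ref{sec:sheaves}) is:

\begin{theorem}
\label{thm:main}
For all $G$, $N$ and $\Sigma$ as above:
\begin{enumerate}
\item
$\zz(\Sigma)$ is a finitely generated $A$-module, hence a coherent sheaf on~$M$.
It carries an action of the Clifford algebra of $H_1(\Sigma)\otimes\Omega$.
\item
There is an isomorphism of Clifford modules
\[
\zz(\Sigma)\big|_{\Mreg}\cong\big(\Ex\Omega\big)^{\otimes g}\big|_{\Mreg}\,.
\]
\item
If~$M_m$ is smooth, then $\zz(\Sigma)$ is flat over $\C[\ff]$ at~$m$, and the state space with mass~$m$ is that of the Rozansky--Witten model:
\[
\zz(\Sigma)\otimes_{\C[\ff]}\C_m\;\cong\;H^\bullet\Big(M_m,\big(\Ex T_{M_m}\big)^{\otimes g}\Big)\,.
\]
\end{enumerate}
\end{theorem}

The theory need not be of quiver type, and it need not be ``good'' in the sense that the monopole formula converges.

The proof does not compute the cohomology of~$\V$ directly.
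After recalling the necessary definitions in Section~\ref{sec:review}, in Section~\ref{sec:operators} we integrate monopole operators $a\in A$ over cycles in~$\Sigma$.
Points give the $A$-module structure, loops give the Clifford action, and the whole surface gives operators~$D_a$ which differentiate along Hamiltonian vector fields.
The central step, in Section~\ref{subsec:fg}, is finite generation: sufficiently unstable Harder--Narasimhan strata of~$\V$ are identified with one another by monopole operators.
A coherent sheaf that can be differentiated in all directions is locally free, and localisation determines its rank.
This proves part~(ii) up to a line bundle, which we trivialise in Section~\ref{subsec:vacuum}.

In Section~\ref{sec:examples} we discuss examples.
The state spaces of \cite{BCR,BCFR} are recovered from abelian gauge theories.
For $T[\mathrm{SU}(n)]$ and the ADHM theory we obtain mirror symmetry of state spaces on all surfaces.

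\medskip

Several ingredients have precedents.
That descendants of local operators satisfy commutation relations governed by a Poisson bracket is explained in \cite{BBBDN}.
Weyl and Clifford algebras of observables on a curve play a central role in the conjectures of \cite{BZSV}, and relations similar to those in Section~\ref{subsec:commutators} appear in \cite{LW} for period sheaves and in \cite{MN} for Quot schemes.
Actions of Coulomb branch algebras on the homology of vortex and quasimap spaces are studied in \cite{BDGHK,HKW,BT}.
The reduction to codimension one and the decomposition of coweights into cones follow the pattern of \cite[Sect.\,5\,\&\,6]{BFN}.
What we add is coherence on an arbitrary curve, and the resulting identification of the sheaf.

We close with two comments on scope.
Firstly, Theorem~\ref{thm:main} compares state spaces together with the operators acting on them.
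We do not construct the maps that the gauge theory should assign to 3-dimensional bordisms.
Secondly, at singular points of~$M_m$ we only prove coherence.
It would be interesting to treat resolutions of Coulomb branches, and to match vortex lines and background fields with the defects of \cite{BCFR}.

\section{Coulomb branches and state spaces}
\label{sec:review}

This section fixes notation and collects known results.
In Section~\ref{subsec:cohomology} we describe the cohomology theory and the correspondences that act on it.
Coulomb branches are reviewed in Section~\ref{subsec:coulomb}, and state spaces are defined in Section~\ref{subsec:states}.

\subsection{Cohomology of quotient stacks}
\label{subsec:cohomology}

We work over~$\C$, with constructible sheaves of $\C$-vector spaces in the classical topology.
A \textsl{quotient stack} is a stack $Y=[X/H]$ with~$X$ a separated algebraic space of finite type and~$H$ connected reductive.
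Quotients by arbitrary linear algebraic groups are of this form, by induction to $\mathrm{GL}_n$.
Let $H_0\subset H$ be a maximal compact subgroup.
For a bounded constructible complex~$\mathcal F$ on~$Y$ we set
\begin{equation}
\label{eq:Hc}
\Hc^i(Y,\mathcal F):=H^{i+\dim H}_{H,\mathrm c}(X,\mathcal F):=H_{\mathrm c}^{i+\dim H}\big(X\times_{H_0}E,\mathcal F\big)\,,
\end{equation}
where~$E$ is a compact free $H_0$-manifold which is highly connected compared to~$i$.
We abbreviate $\Hc(Y):=\bigoplus_i\Hc^i(Y,\C)$.

This does not depend on the presentation.
Indeed, given a second one $Y=[X'/H']$, the space $X\times_YX'$ with the group $H\times H'$ is a third.
The group~$H'_0$ acts freely on it, and the quotient is an orientable bundle over~$X$ with fibre $H'/H'_0\cong\mathbb R^{\dim H'}$.
The Thom isomorphisms identify the resulting groups, transitively if the Koszul sign rule is used for the shifts.

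For a variety, \eqref{eq:Hc} is ordinary cohomology with compact supports, while $\Hc(BH)$ is $H^\bullet(BH)$ up to a shift.
There are long exact sequences for open and closed substacks, and Thom isomorphisms for bundles of affine spaces.
If $f\colon Y'\lra Y$ is representable and separated, then presentations pull back along~$f$, so $\Hc(Y,f_!\mathcal F)=\Hc(Y',\mathcal F)$.
In particular, proper representable maps have pullbacks~$f^*$ on~$\Hc$.

We also use the \textsl{bivariant groups} of \cite{FM},
\begin{equation}
H^i\big(Y'\xrightarrow{\,f\,}Y\big):=\Hom\big(f_!\C_{Y'},\C_Y[i]\big)\,.
\end{equation}
They have products, proper pushforwards, and pullbacks along arbitrary maps to~$Y$.
For smooth~$Y$ they are the Borel--Moore homology groups of~$Y'$.
A bivariant class~$a$ induces a map $f_a\colon\Hc(Y')\lra\Hc(Y)$.
Products act by composition, and the pushforward of~$a$ along a proper map~$\pi$ acts as~$a$ precomposed with~$\pi^*$.
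By base change, the maps~$f_a$ commute with proper pullbacks and with extension by zero from open substacks.

It follows that for a groupoid $s,t\colon\R\rightrightarrows\X$ with ind-proper representable source and target maps, $H(\R\xrightarrow{\,t\,}\X)$ is an algebra.
The product $ab$ is obtained by pulling~$b$ back along~$s$, multiplying with~$a$, and pushing forward along the composition $\R\times_\X\R\lra\R$.
Suppose that~$\R$ acts on a stack $Y\lra\X$, i.\,e.\ there is a groupoid $\mathcal H\rightrightarrows Y$ over~$\R$ such that the squares for both~$s$ and~$t$ are cartesian.
Then the same rules show that this algebra acts on $\Hc(Y)$ by
\begin{equation}
\label{eq:action}
\Hc(Y)\xrightarrow{\ s^*\ }\Hc(\mathcal H)\xrightarrow{\ t_a\ }\Hc(Y)\,.
\end{equation}
Here we replace~$\mathcal H$ by a closed substack, proper over~$Y$, which supports the pullback of~$a$.
No smoothness of~$Y$ is required.

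\subsection{The Coulomb branch}
\label{subsec:coulomb}

Fix a maximal torus $T\subset G$ of rank~$r$ and a Borel subgroup containing it, with unipotent radical~$U$.
Let~$W$ be the Weyl group, let $2\rho$ be the sum of positive roots, and put
\begin{equation}
S:=H^\bullet\big(B(G\times F)\big)=\C[\ft\times\ff]^W\,.
\end{equation}
Let $\OO=\C[\![z]\!]$.
The stack $\X:=[N_\OO/(G_\OO\times F)]$ classifies pairs $(P,\phi)$ on the formal disc.
Let~$\R$ classify two such pairs $(P,\phi)$, $(P',\phi')$ together with an isomorphism over the punctured disc, where~$s$ and~$t$ remember the first and second pair, respectively.
Trivialising~$P'$ gives $\R=[R/(G_\OO\times F)]$ with
\begin{equation}
R=\big\{([h],n)\in\Gr_G\times N_\OO\;\big|\;n\in hN_\OO\big\}\,.
\end{equation}
For a dominant coweight~$\lambda$, we say that $(P,P')$ has \textsl{position} $\leq\lambda$ if $[h]$ lies in the closure of the orbit $\Gr^\lambda=G_\OO z^\lambda$.

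The part of~$\R$ of position $\leq\lambda$ is projective over~$\X$, and it is pulled back from a finite jet truncation of~$\X$.
Bivariant groups are computed at such a finite level.
They stabilise as the level grows, and we take their colimit over~$\lambda$.
With this convention
\begin{equation}
A:=H\big(\R\xrightarrow{\,t\,}\X\big)=H_\bullet^{G_\OO\times F}(R)
\end{equation}
is the convolution algebra of \cite[Sect.\,3]{BFN}, written in the language of groupoids.
Equivariance for loop rotation gives its quantisation~$A_\hbar$, where we take~$\hbar$ to be the first Chern class of the tangent line of the disc.
We use the following results.

\begin{itemize}
\item[(C1)]
$A_\hbar$ is concentrated in even degrees and free over its commutative subalgebra $S[\hbar]$.
The quotient $A=A_\hbar/\hbar$ is a finitely generated commutative domain, graded by $\pi_1(G)$ \cite[Sect.\,2,\,5\,\&\,6]{BFN}.
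Hence $\varpi\colon M\lra(\ft\times\ff)/W$ is flat, and $\{a,b\}:=\hbar^{-1}[a,b]\bmod\hbar$ is a $\C[\ff]$-linear Poisson bracket on~$A$.
\item[(C2)]
The bracket is nondegenerate on the fibres of $\Mreg\lra\ff$.
For $m=0$ this is \cite[Prop.\,6.15]{BFN}.
The proof is a check in codimension one, which applies equally to the family.
\item[(C3)]
$A$ is filtered by position, and the graded pieces are the homology groups of the parts $R_\lambda\subset R$ over $\Gr^\lambda$ \cite[Sect.\,6]{BFN}.
In particular, there is an element $r_\lambda\in A$ of position $\leq\lambda$ which restricts to the fundamental class of~$R_\lambda$.
Note that $R_\lambda\subset\Gr^\lambda\times N_\OO$ is the zero locus of the tautological section of the vector bundle with fibres $N_\OO/(N_\OO\cap hN_\OO)$.
\item[(C4)]
For $N=0$ we have $M=J\times\ff$, where $J\lra\ft/W$ is the smooth group scheme of regular centralisers of the dual group~$G^\vee$.
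The $\pi_1(G)$-grading corresponds to translation by the centre of~$G^\vee$ \cite{BFM,YZ}.
\end{itemize}

\subsection{State spaces}
\label{subsec:states}

The stack~$\V$ in \eqref{eq:V} is the union of the preimages~$\V_{\mathcal U}$ of the quasi-compact open substacks $\mathcal U\subset\Bun_G(\Sigma)$.
Fix a point $x\in\Sigma$.
If we add a trivialisation of~$P$ on the divisor~$kx$, with~$k$ large depending on~$\mathcal U$, we obtain a quasi-projective scheme~$\Vf_k$, cf.\ \cite[Sect.\,3]{Var}.
Its quotient by $G(\OO/z^k)\times F$ is~$\V_{\mathcal U}$, which is therefore a quotient stack.

\begin{definition}
\label{def:Z}
The \textsl{state space} is $\zz(\Sigma):=\operatorname{colim}_{\mathcal U}\Hc(\V_{\mathcal U})$.
\end{definition}

We usually write~$\zz$ for $\zz(\Sigma)$.
It is graded by cohomological degree and by the topological type in $\pi_1(G)$.
Since $[\Vf_k/(G\times F)]\lra\V_{\mathcal U}$ is a bundle of affine spaces, we have
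\begin{equation}
\label{eq:framed}
\Hc(\V_{\mathcal U})\cong H^\bullet_{G\times F,\mathrm c}\big(\Vf_k\big)
\end{equation}
up to a shift.
In particular, this is a finitely generated module over~$S$, acting by characteristic classes of~$P|_x$.
The same holds for every locally closed substack of~$\V_{\mathcal U}$.
The ordinary compactly supported cohomology of the stack is recovered from~$\zz$ in Remark~\ref{rem:ordinary}.

\section{Monopole operators and their descendants}
\label{sec:operators}

In Section~\ref{subsec:moving} we let the insertion point of a monopole operator move over~$\Sigma$.
In Section~\ref{subsec:commutators} we compute what happens when two insertion points collide.

\subsection{Moving insertion points}
\label{subsec:moving}

Let $C\lra B$ be a smooth family of curves over a smooth base, with a line bundle~$\mathcal N$ on~$C$.
The main case is $C=\Sigma$ over a point, with $\mathcal N=K^{1/2}$.
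For $n\in\{1,2\}$ let~$\X_n$ be the stack over the fibre power~$C^n$ which classifies, modulo~$F$, points $y_1,\dots,y_n$ together with a $G$-bundle~$P$ and a section of $N_P\otimes\mathcal N$ on their formal neighbourhood.
Its jet truncations are smooth over~$C^n$.
Let $\R_n\rightrightarrows\X_n$ be the groupoid of isomorphisms away from the points~$y_i$.
It is closed in a bundle of Beilinson--Drinfeld Grassmannians, so we have algebras
\begin{equation}
\Ab_n:=H\big(\R_n\xrightarrow{\,t\,}\X_n\big)\,.
\end{equation}

The groupoid~$\R_1$ is a locally trivial family over~$C$ with fibre~$\R$.
Its structure group $\operatorname{Aut}(\OO)\ltimes\OO^\times$ changes the local coordinate and the trivialisation of~$\mathcal N$.
Up to a pro-unipotent group it consists of loop rotations and of scalars, and the latter act through~$F$.
Pullback along the classifying map thus gives an algebra map
\begin{equation}
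\label{eq:spread}
A_\hbar\lra\Ab_1\,,\qquad\hbar\longmapsto c_1(T_{C/B})\,.
\end{equation}
The pullback of~$\R_1$ along either restriction map $\X_2\lra\X_1$ is the closed subgroupoid of~$\R_2$ of modifications at the respective point.
This gives two algebra maps $\Ab_1\lra\Ab_2$, and we denote the images of $a\in A_\hbar$ by $a_1,a_2\in\Ab_2$.

Now take $C=\Sigma$.
By Beauville--Laszlo gluing, $\R_n$ acts on $\Sigma^n\times\V\lra\X_n$.
Modifications of bounded position move a quasi-compact open substack of $\Bun_G$ into another one.
Hence \eqref{eq:action} passes to the colimit, and $\Ab_n$ acts $H^\bullet(\Sigma^n)$-linearly on $H^\bullet(\Sigma^n)\otimes\zz$.
Let~$\gamma_i$ be a basis of $H_1(\Sigma)$ with dual basis~$e^i$.
We expand the action of $a\in A_\hbar$ on $H^\bullet(\Sigma)\otimes\zz$ as
\begin{equation}
\label{eq:descendants}
\Phi(a)=1\otimes a+\sum_ie^i\otimes\psi_{\gamma_i}(a)+[\mathrm{pt}]\otimes D_a\,.
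\end{equation}
Here~$a$ and~$D_a$ are even operators on~$\zz$, while $\psi_\gamma(a)$ is odd and linear in~$\gamma$.

Since~$\hbar$ acts by a class in $H^2(\Sigma)$, the operators~$a$ and $\psi_\gamma(a)$ only depend on the image of~$a$ in~$A$.
For $a\in A$ we define~$D_a$ by choosing any lift to~$A_\hbar$.
The components of $\Phi(ab)=\Phi(a)\Phi(b)$ in $H^0(\Sigma)$ and $H^1(\Sigma)$ show that~$\zz$ is an $A$-module, and that
\begin{equation}
\label{eq:Leibniz}
\psi_\gamma(ab)=\psi_\gamma(a)\,b+a\,\psi_\gamma(b)\,.
\end{equation}
By base change, the $A$-module structure is the action \eqref{eq:action} at any fixed point $y\in\Sigma$.
For $c\in S$, the operator $\Phi(c)$ is multiplication with a characteristic class of the universal bundle on $\Sigma\times\V$.
In particular $\psi_\gamma(c)=0$ for $c\in\C[\ff]$.

\subsection{Commutation relations}
\label{subsec:commutators}

\begin{proposition}
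\label{prop:relations}
For $a,b\in A$ and $\gamma,\gamma'\in H_1(\Sigma)$ we have
\begin{align}
[\psi_\gamma(a),b]&=0\,,\label{eq:rel1}\\
\psi_\gamma(a)\psi_{\gamma'}(b)+\psi_{\gamma'}(b)\psi_\gamma(a)&=(\gamma\cdot\gamma')\,\{a,b\}\,,\label{eq:rel2}\\
[D_a,b]&=\{a,b\}\,,\label{eq:rel3}
\end{align}
for a suitable overall sign of the intersection form.
\end{proposition}

\begin{proof}
Lift $a,b$ to~$A_\hbar$, and first consider an arbitrary family $C\lra B$.
Away from the diagonal $\Delta\colon C\lra C^2$, the groupoid~$\R_2$ is the product of two copies of~$\R_1$, relative to $B\times BF$.
There both $a_1b_2$ and $b_2a_1$ are the external product of the even classes~$a$ and~$b$.
Over the diagonal, $\R_2$ restricts to~$\R_1$.
The exact sequence in Borel--Moore homology therefore provides $c\in\Ab_1$ with
\begin{equation}
\label{eq:diag}
[a_1,b_2]=\Delta_*c\,.
\end{equation}
Restriction to the diagonal is an algebra map $\Ab_2\lra\Ab_1$.
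Applying it to \eqref{eq:diag} and using the self-intersection formula, we find
\begin{equation}
\label{eq:selfint}
[a,b]=c_1(T_{C/B})\cdot c\qquad\text{in }\Ab_1\,.
\end{equation}

To determine~$c$ we choose a family in which $c_1(T_{C/B})$ can be cancelled.
Let~$\widetilde C$ be the blow-up of $\Sigma\times\mathbb A^1$ at $(x,0)$, with the strict transform of $\Sigma\times\{0\}$ removed.
This is a smooth $\C^\times$-equivariant family over~$\mathbb A^1$ with general fibre~$\Sigma$ and special fibre $T_x\Sigma$.
Take $C=[\widetilde C/\C^\times]$ and $B=[\mathbb A^1/\C^\times]$, and let~$\mathcal N$ be the pullback of~$K^{1/2}$.

The origin of $T_x\Sigma$ is a fixed point, and~$\C^\times$ acts on its formal neighbourhood in the fibre by loop rotation.
Restricting \eqref{eq:selfint} to it gives $[a,b]=\hbar\,c|_0$ in~$A_\hbar$.
So the non-equivariant restriction of~$c$ to the origin is $\{a,b\}$.
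The homology groups of the fibres of~$\R_1$ form a constant local system on~$\widetilde C$, because the structure group is connected, and~$\widetilde C$ is connected as well.
Thus~$c$ restricts to $\{a,b\}$ at every point of~$\widetilde C$.

Finally we restrict \eqref{eq:diag} to the general fibre~$\Sigma$ and let both sides act on $H^\bullet(\Sigma^2)\otimes\zz$.
The class $\Delta_*c$ acts as the composite of $\Delta^*$, the action of~$c$, and~$\Delta_*$.
Writing $\Phi_1,\Phi_2$ for \eqref{eq:descendants} in the two factors, we obtain
\begin{equation}
\big[\Phi_1(a),\Phi_2(b)\big]\equiv[\Delta]\otimes\{a,b\}\qquad\text{modulo }H^{\geq3}(\Sigma^2)\otimes\End(\zz)\,.
\end{equation}
The K\"unneth components in $H^1\otimes H^0$, $H^1\otimes H^1$ and $H^2\otimes H^0$ are \eqref{eq:rel1}, \eqref{eq:rel2} and \eqref{eq:rel3}, respectively.
\end{proof}

By \eqref{eq:Leibniz} and \eqref{eq:rel1}, $\psi_\gamma$ is a $\C[\ff]$-linear derivation $A\lra\End_A(\zz)$.
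Hence we get an $A$-linear map
\begin{equation}
\label{eq:Clifford}
H_1(\Sigma)\otimes\Omega\lra\End_A(\zz)\,,\qquad\gamma\otimes\mathrm da\longmapsto\psi_\gamma(a)\,.
\end{equation}
By \eqref{eq:rel2} this is a Clifford action for the symmetric form given by the product of the intersection form and the Poisson bivector.
According to (C2), this form is nondegenerate on~$\Mreg$.

\section{State spaces as sheaves on the Coulomb branch}
\label{sec:sheaves}

We now prove Theorem~\ref{thm:main}.
Finite generation is established in Section~\ref{subsec:fg}.
In Section~\ref{subsec:localisation} we compare a theory with the smaller theories obtained by breaking the gauge group.
This gives local freeness in Section~\ref{subsec:free}, and it identifies the remaining line bundle in Section~\ref{subsec:vacuum}.

\subsection{Finite generation}
\label{subsec:fg}

We recall the Harder--Narasimhan stratification from \cite{Beh,Sch}.
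A reduction of a $G$-bundle to a standard parabolic subgroup~$Q$ with Levi subgroup~$L$ has a \textsl{slope}, which is a rational coweight central in~$L$.
Every~$P$ has a unique \textsl{canonical reduction}, characterised by two properties: its $L$-bundle is semistable, and its slope $\nu(P)$ is dominant with centraliser~$L$.
We call $\nu(P)$ the \textsl{type} of~$P$.
Every parabolic reduction of~$P$ has slope $\leq\nu(P)$, where $\nu\leq\nu'$ means that $\nu'-\nu$ is a nonnegative rational combination of positive coroots.
Types form a discrete set and can only increase under specialisation, and the bundles of type~$\nu$ form a quasi-compact locally closed substack $\Bun_\nu$.
We write $\V_\nu\subset\V$ for its preimage.

If~$P$ has type~$\nu$, then an irreducible representation of~$L$ with a weight~$\chi$ gives a semistable vector bundle of slope $\langle\chi,\nu\rangle$ \cite{RR}.
After tensoring with $K^{1/2}$, this bundle satisfies
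\begin{equation}
\label{eq:vanishing}
H^1=0\quad\text{if }\langle\chi,\nu\rangle>g\,,\qquad\qquad H^0=0\quad\text{if }\langle\chi,\nu\rangle<-g\,.
\end{equation}
Let~$\lambda$ be a dominant coweight.
We call a type~$\nu$ \textsl{deep in the direction}~$\lambda$ if the following holds for every~$\chi$ which is a root or a $T$-weight of~$N$: if $\langle\chi,\lambda\rangle\neq0$, then $\langle\chi,\nu\rangle$ has the same sign and absolute value $>g$.
In this case~$\lambda$ is central in~$L$, and $\nu$ and $\nu+\lambda$ have the same parabolic~$Q$.
Throughout this section, modifications take place at a fixed point $y\in\Sigma$.

\begin{lemma}
\label{lem:HN}
If $(P,P')$ has position $\leq\lambda$, then $\nu(P')\leq\nu(P)+\lambda$.
Let~$\nu$ be deep in the direction~$\lambda$, and consider the pairs of position $\leq\lambda$ and types $(\nu,\nu+\lambda)$.
\begin{enumerate}
\item
For given~$P$ there is exactly one such pair.
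In a trivialisation of the canonical reduction of~$P$ near~$y$, it is $P'=z^{-\lambda}P$.
\item
For given~$P'$ these pairs form an affine space which is open in $\Gr^\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let~$P'_Q$ be the canonical reduction of~$P'$.
As $G/Q$ is projective, it induces a reduction~$P_Q$ of~$P$.
Trivialise~$P'_Q$ on the disc at~$y$.
Then~$P$ is a point of $\overline{\Gr^\lambda}$ in some orbit $U(\C(\!(z)\!))z^\mu$, and all $W$-conjugates of~$\mu$ are $\leq\lambda$ \cite[Sect.\,3]{MV}.
The slope of~$P_Q$ is $\nu(P')-\bar\mu$, where~$\bar\mu$ is the average of~$\mu$ over the Weyl group of~$L$.
Hence
\[
\nu(P')\leq\nu(P)+\bar\mu\leq\nu(P)+\lambda\,.
\]

For types $(\nu,\nu+\lambda)$ we have equality, which forces $\mu=\lambda$.
The intersection of $U(\C(\!(z)\!))z^\lambda$ with $\overline{\Gr^\lambda}$ is $U(\OO)z^\lambda$, an affine space open in $\Gr^\lambda$.
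For every point of it, the $L$-bundles of~$P_Q$ and~$P'_Q$ differ by the central twist~$\lambda y$.
So~$P_Q$ is canonical and~$P$ has type~$\nu$, which proves~(ii).
After changing the trivialisation by an element of $U(\OO)$, we have $P'=z^{-\lambda}P$.
This formula is independent of the trivialisation of~$P_Q$, because $z^\lambda Q(\OO)z^{-\lambda}\subset Q(\OO)$.
For every~$P$ of type~$\nu$ it defines a bundle of type $\nu+\lambda$, again because the twist is central.
This proves~(i).
\end{proof}

We call $\langle2\rho,\nu\rangle\in\mathbb Z_{\geq0}$ the \textsl{height} of~$\nu$.
Let $\V_{\leq n}\subset\V$ be the open substack where the height is at most~$n$, and let~$\V_n$ be its closed substack of height~$n$.
They are quasi-compact in each topological type, and we take~$\Hc$ to be the direct sum over topological types.
Distinct types of equal height are incomparable, so
\begin{equation}
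E:=\bigoplus_n\Hc(\V_n)=\bigoplus_\nu\Hc(\V_\nu)\,.
\end{equation}
Similarly we filter~$A$ by the height of the position, and write $\gr A$ for the associated graded algebra.

Let $a\in A$ have height $\leq l$, and let~$\mathcal H$ be the corresponding bounded part of the groupoid over~$\V$.
By Lemma~\ref{lem:HN}, $a$ maps $\Hc(\V_{\leq n})$ to $\Hc(\V_{\leq n+l})$, and
\begin{equation}
\label{eq:Y}
Y:=s^{-1}(\V_n)\cap t^{-1}(\V_{n+l})=s^{-1}(\V_{\leq n})\cap t^{-1}(\V_{n+l})\subset\mathcal H
\end{equation}
is proper over~$\V_n$ and open in $t^{-1}(\V_{n+l})$.
So \eqref{eq:action} applied to~$Y$ defines a map $\Hc(\V_n)\lra\Hc(\V_{n+l})$.
By base change it is compatible with the restrictions from~$\V_{\leq n}$ and~$\V_{\leq n+l}$.
It vanishes if~$a$ has height $<l$.
It is also multiplicative in~$a$, since a composite of two modifications raises the height by the maximal amount only if both do.
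Thus~$E$ is a $\gr A$-module.

\begin{lemma}
\label{lem:shift}
If~$\nu$ is deep in the direction~$\lambda$, then~$r_\lambda$ maps $\Hc(\V_\nu)$ isomorphically onto $\Hc(\V_{\nu+\lambda})$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:HN}, the part~$Y_\nu$ of \eqref{eq:Y} over~$\V_\nu$ maps to~$\V_{\nu+\lambda}$.
It classifies the pairs $(P,P')$ described in that lemma, together with a section~$\phi$ which is regular for both.
Let $N^{>0}\subset N^{\geq0}\subset N$ be the sums of the weight spaces on which~$\lambda$ is positive and nonnegative, respectively.
They are $Q$-stable.

We first consider the source map.
By \eqref{eq:vanishing}, every section of $N_P\otimes K^{1/2}$ lies in $N^{\geq0}_P\otimes K^{1/2}$.
Since $P'=z^{-\lambda}P$, we have $N^{\geq0}_P\subset N^{\geq0}_{P'}$, so every such section is regular for~$P'$.
Therefore each fibre of the proper map $s\colon Y_\nu\lra\V_\nu$ is a single point, and~$s^*$ is an isomorphism.

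Next we consider the target map.
The map $t_{r_\lambda}$ is induced by a morphism between the $!$-pushforwards to $\Bun_{\nu+\lambda}$ of the constant sheaves on~$Y_\nu$ and~$\V_{\nu+\lambda}$.
It suffices to show that this morphism is an isomorphism on the stalk at each~$P'$.
Put $\Gamma:=H^0(\Sigma,N_{P'}\otimes K^{1/2})$, and let $\mathbb A\subset\Gr^\lambda$ be the affine space of Lemma~\ref{lem:HN}(ii).
The fibre~$Y_{P'}$ of~$Y_\nu$ is the zero locus in $\mathbb A\times\Gamma$ of the section in (C3).
Over $P\in\mathbb A$, this section is the evaluation map
\[
\Gamma\lra\big(N_{P'}/(N_{P'}\cap N_P)\big)\otimes K^{1/2}\cong\big(N^{>0}_{P'}/N^{>0}_P\big)\otimes K^{1/2}\,.
\]
It is surjective, because $H^1(\Sigma,N^{>0}_P\otimes K^{1/2})=0$ by \eqref{eq:vanishing}.
Hence~$Y_{P'}$ is a vector subbundle of $\mathbb A\times\Gamma$, cut out transversally.
By (C3), the map on stalks is the Gysin map of this subbundle followed by integration over~$\mathbb A$,
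\[
H^\bullet_{\mathrm c}(Y_{P'})\lra H^\bullet_{\mathrm c}(\mathbb A\times\Gamma)\lra H^\bullet_{\mathrm c}(\Gamma)\,.
\]
Both are isomorphisms of 1-dimensional spaces.
\end{proof}

\begin{proposition}
\label{prop:fg}
$\zz$ is a finitely generated $A$-module.
\end{proposition}

\begin{proof}
The hyperplanes of the nonzero $T$-weights of~$N$ cut the dominant chamber into finitely many closed rational cones.
For each of them choose finitely many coweights~$\lambda_j$ which generate it as a convex cone.
Write a given type as $\nu'=\sum_jc_j\lambda_j$ with $c_j\geq0$, using the generators of one cone.
No root or weight changes sign on that cone.
So if $c_j>g+1$, then $\nu'-\lambda_j$ is deep in the direction~$\lambda_j$, and it is again a type, by a central twist.
After finitely many such subtractions we reach a bounded set, which contains only finitely many types.

Each $\Hc(\V_\nu)$ is finitely generated over~$S$.
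By Lemma~\ref{lem:shift}, $E$ is therefore finitely generated over the subalgebra $A'\subset\gr A$ generated by~$S$ and the symbols of the~$r_{\lambda_j}$.
This algebra is commutative and Noetherian.

Now filter~$\zz$ by the images of the groups $\Hc(\V_{\leq n})$.
The exact sequences
\[
\Hc(\V_{\leq n-1})\lra\Hc(\V_{\leq n})\lra\Hc(\V_n)
\]
show that $\gr\zz$ is a quotient of an $A'$-submodule of~$E$, namely of the sum of the images of the second maps.
Hence $\gr\zz$ is finitely generated.
The filtration is exhaustive and starts at $n=0$, so lifts of homogeneous generators generate~$\zz$ over~$A$.
\end{proof}

Together with \eqref{eq:Clifford}, this proves Theorem~\ref{thm:main}(i).

\subsection{Localisation}
\label{subsec:localisation}

Let $p\in\ft\times\ff$.
Its centraliser $G_p\subset G$ is a Levi subgroup, which acts on the kernel $N^p\subset N$ of~$p$.
We mark the objects associated with the theory $(G_p,N^p)$ by a subscript~$p$.
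The map $S\lra S_p$ is \'etale at~$p$.
For a module over~$S$ or~$S_p$, a subscript~$(p)$ denotes base change to the local ring of~$S_p$ at~$p$.

\begin{lemma}
\label{lem:loc}
There are isomorphisms
\[
A_{(p)}\cong(A_p)_{(p)}\,,\qquad\zz_{(p)}\cong(\zz_p)_{(p)}
\]
which are compatible with products, module structures and the operators~$\psi_\gamma$.
They are transitive under passage to a still smaller theory.
\end{lemma}

\begin{proof}
Let $T_p\subset T\times F$ be the smallest subtorus whose Lie algebra contains~$p$.

For the algebras this is the localisation of \cite[Sect.\,5]{BFN}, which we need in the following form.
Given $a\in A$, pull it back along $\X_p\lra\X$ to a class on $\R\times_{t,\X}\X_p$.
The $T_p$-fixed locus of this stack is~$\R_p$.
By the localisation theorem there is a unique $a^p\in(A_p)_{(p)}$ such that
\begin{equation}
\label{eq:ap}
\text{pullback of }a\;=\;\text{pushforward of }a^p\,.
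\end{equation}
At a finite jet level, pushforward from the fixed locus to~$R$ is an isomorphism after localisation.
Its composite with our pullback is multiplication with the Euler class of the jets of $N/N^p$, which is invertible at~$p$.
So $a\longmapsto a^p$ is bijective on localisations.
It is multiplicative, because pullback preserves bivariant products and~$s$ maps~$\R_p$ to~$\X_p$.

For the state spaces we use \eqref{eq:framed}, which gives $\Hc(\V_{\mathcal U})\otimes_SS_p=H^\bullet_{G_p\times F,\mathrm c}(\Vf_k)$.
A point of~$\Vf_k$ is fixed by~$T_p$ precisely if the action of~$T_p$ on the trivialisation extends to an action on~$P$ which, combined with the flavour action, preserves~$\phi$.
Such an action amounts to a reduction of~$P$ to~$G_p$, compatible with the trivialisation, for which~$\phi$ takes values in~$N^p$.
Thus the fixed locus is the scheme~$\Vf_k$ of the theory $(G_p,N^p)$, and restriction to it is an isomorphism after localisation at~$p$.

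The passage from level $k+1$ to level~$k$ is integration over an affine space modelled on~$\fg$.
It commutes with restriction up to the Euler class
\[
e_p:=\prod_{\alpha(p)\neq0}\alpha\;\in S_p
\]
of $\fg/\fg_p$, where the product runs over roots.
Hence restriction multiplied by $e_p^{1-k}$ is independent of~$k$.
In the colimit over~$\mathcal U$ we obtain an isomorphism $\operatorname{res}\colon\zz_{(p)}\lra(\zz_p)_{(p)}$.

It remains to compare the operators.
Choose a Zariski open $\Sigma^\circ\subset\Sigma\setminus\{x\}$ with an \'etale coordinate and a trivialisation of $K^{1/2}$.
Since $H^{\leq1}(\Sigma)$ injects into $H^\bullet(\Sigma^\circ)$, the operators~$a$ and $\psi_\gamma(a)$ are determined by the restriction of $\Phi(a)$ to~$\Sigma^\circ$.
Over~$\Sigma^\circ$ the family~$\R_1$ is constant, and modifications preserve trivialisations on~$kx$.
Write $a^p=a'/c$ with $a'\in A_p$, $c\in S_p$ and $c(p)\neq0$, where we choose~$c$ such that \eqref{eq:ap} multiplied by~$c$ holds before localisation.
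Base change to the fixed locus then gives
\[
\Phi(c)\circ\operatorname{res}\circ\,\Phi(a)=\Phi(a')\circ\operatorname{res}\qquad\text{over }\Sigma^\circ\,.
\]
Here $\Phi(c)$ is the sum of~$c$ and a nilpotent operator, so it is invertible after localisation.
The components in~$H^0$ and~$H^1$ show that $\operatorname{res}$ intertwines~$a$ with~$a^p$, and $\psi_\gamma(a)$ with $\psi_\gamma(a^p)$.
Transitivity is clear from the construction.
\end{proof}

The smallest theory is $(T,0)$, whose objects we mark by a subscript~$T$.
Its algebra $A_T=\bigoplus_\lambda\C[\ft\times\ff]\,r_\lambda$ is the group algebra of the coweight lattice.
Its moduli stack is the disjoint union over coweights~$d$ of the stacks $\Jac^d\times B(T\times F)$, where $\Jac^d\cong\Jac(\Sigma)^r$ parametrises $T$-bundles of degree~$d$.
The operator~$r_\lambda$ is translation by~$\lambda y$, so
\begin{equation}
\label{eq:torus}
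\zz_T=A_T\otimes H^\bullet(\Jac^0)
\end{equation}
is free of rank~$2^{2gr}$.
For $\chi\in\ft^*$, the operators $\psi_\gamma(\chi)$ are cup products with the K\"unneth components of the Chern classes of the Poincar\'e bundle, and these span $H^1(\Jac^d)$.
Their common kernel is therefore $A_T\cdot\omega$, where $\omega\in H^{2gr}(\Jac^0)$ is the class of a point.

If we add matter~$N$ on which~$T$ acts trivially, then the algebra is unchanged, and the moduli stack is multiplied by the vector space $N\otimes H^0(\Sigma,K^{1/2})$.
By the Thom isomorphism, the state space is again free of rank~$2^{2gr}$.

\subsection{Local freeness}
\label{subsec:free}

\begin{proposition}
\label{prop:free}
On~$\Mreg$ the sheaf~$\zz$ is locally free of rank~$2^{2gr}$.
\end{proposition}

\begin{proof}
Fix $m\in\ff$.
By Proposition~\ref{prop:fg}, the modules $\mathcal E_j:=\Tor_j^{\C[\ff]}(\zz,\C_m)$ are coherent sheaves on~$M_m$.
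By \eqref{eq:rel3} the operators~$D_a$ are $\C[\ff]$-linear, so they act on~$\mathcal E_j$ and still satisfy $[D_a,b]=\{a,b\}$.
This means that over the dual numbers, $1+\varepsilon D_a$ is an automorphism of~$\mathcal E_j$ covering the automorphism $1+\varepsilon\{a,-\}$ of~$M_m$.
Hence the Fitting ideals of~$\mathcal E_j$ are stable under Hamiltonian vector fields.

By (C2), these vector fields span the tangent spaces of $M_m\cap\Mreg$.
On a connected smooth variety, a nonzero ideal which is stable under such a set of vector fields is the unit ideal, since differentiation lowers the order of vanishing.
So each~$\mathcal E_j$ is locally free on $M_m\cap\Mreg$.

As~$\varpi$ is flat, every component of $M_m\cap\Mreg$ contains points over some $p=(\tau,m)$ with~$\tau\in\ft$ generic.
For such~$p$ we have $G_p=T$, and~$T$ acts trivially on~$N^p$.
By Lemma~\ref{lem:loc} and \eqref{eq:torus}, $\zz$ is free of rank~$2^{2gr}$ near these points.
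It follows that on all of $M_m\cap\Mreg$ we have $\mathcal E_1=0$, and that~$\mathcal E_0$ is locally free of rank~$2^{2gr}$.
The local criterion for flatness completes the proof.
\end{proof}

Choose a decomposition $H_1(\Sigma)=\mathfrak a\oplus\mathfrak b$ into Lagrangian subspaces.
On~$\Mreg$, the subbundles $\mathfrak a\otimes\Omega$ and $\mathfrak b\otimes\Omega$ are complementary and isotropic for the form in \eqref{eq:rel2}.
The Clifford algebra is thus the endomorphism algebra of the spinor bundle
\begin{equation}
\Ex(\mathfrak b\otimes\Omega)\cong\big(\Ex\Omega\big)^{\otimes g}\,,
\end{equation}
on which $\mathfrak b\otimes\Omega$ acts by exterior multiplication and $\mathfrak a\otimes\Omega$ by contraction.
Since~$\Omega$ has rank~$2r$, the spinor bundle has rank $2^{2gr}$, the same as~$\zz$.
By Morita equivalence there is a line bundle~$\Lc$ on~$\Mreg$ with
\begin{equation}
\label{eq:L}
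\zz\big|_{\Mreg}\cong\Ex(\mathfrak b\otimes\Omega)\otimes\Lc\,.
\end{equation}

\subsection{The vacuum line}
\label{subsec:vacuum}

It remains to show that~$\Lc$ is trivial.
This is where we use that the twisting bundle $K^{1/2}$ has degree $g-1$.

Let $M^\circ\subset\Mreg$ be the open subset where~$\varpi$ is smooth.
On it, the differentials of the basic invariants in $\C[\ft]^W$ span a trivial Lagrangian subbundle $\Omega_0\subset\Omega$.
Let
\begin{equation}
\Kc\subset\zz
\end{equation}
be the common kernel of the operators $\psi_\gamma(c)$ for all $c\in S$ and all~$\gamma$.
The common kernel of $H_1(\Sigma)\otimes\Omega_0$ in the spinor bundle is the trivial line bundle $\det(\mathfrak b\otimes\Omega_0)$.
So by \eqref{eq:L}, $\Kc$ restricts to a line subbundle of~$\zz|_{M^\circ}$ which is isomorphic to~$\Lc$.

For generic~$p$ we have $(G_p,N^p)=(T,0)$.
Under the isomorphism of Lemma~\ref{lem:loc} we define
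\begin{equation}
\label{eq:sigma}
\sigma:=\Big(\prod_\alpha\alpha\Big)^g\cdot\Big(\prod_{\chi|_\ft=0}\chi\Big)^{h^0(K^{1/2})}\cdot\omega\,,
\end{equation}
where~$\alpha$ runs over all roots, and~$\chi$ runs with multiplicity over those $(T\times F)$-weights of~$N$ that are trivial on~$T$.
The Weyl group acts holomorphically on the fixed locus, so it fixes the point class~$\omega$.
It also fixes the two products.
Hence~$\sigma$ descends to a rational section of~$\Kc$ on~$M$.

\begin{proposition}
\label{prop:vacuum}
Every prime divisor of~$M$ meets~$M^\circ$, and~$\sigma$ generates~$\Kc$ at its generic point.
\end{proposition}

\begin{proof}
Away from the hyperplanes in $\ft\times\ff$ defined by roots and by weights of~$N$, this follows from \eqref{eq:torus}.
By flatness of~$\varpi$, every other prime divisor dominates the image of one of these hyperplanes.
Let~$p$ be a general point of such a hyperplane.
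By our assumption on~$F$, no weight is proportional to a root, and proportional weights are equal.
Moreover, all factors in \eqref{eq:sigma} which do not define the given hyperplane are units at~$p$.
By Lemma~\ref{lem:loc} we may therefore replace $(G,N)$ by $(G_p,N^p)$, which leaves three cases.

\medskip

\noindent\textsl{Case 1: $G=T$ and $N=\C_\chi^{\oplus k}$ with $\chi|_\ft=0$.}
Here $A=A_T$, and~$\V$ is a trivial vector bundle of rank $k\,h^0(K^{1/2})$ over the stack for $(T,0)$.
Restriction to the zero section maps the Thom class to $\chi^{k\,h^0(K^{1/2})}$.
Thus $\Kc=A\cdot\sigma$.

\medskip

\noindent\textsl{Case 2: $G=T$ and $N=\C_\chi^{\oplus k}$ with $\chi|_\ft\neq0$.}
Write $\chi(d)$ for the pairing of~$\chi$ with a coweight~$d$ of~$T$, and let~$r_d$ denote the generators of~$A_T$.
By (C3) and \eqref{eq:ap}, the embedding $A\subset A_T$ identifies the part of degree~$d$ with
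\begin{equation}
\label{eq:Ad}
A^d=\C[\ft\times\ff]\cdot\chi^{k\max(0,\chi(d))}\,r_d\,.
\end{equation}
If $\chi(d)\neq0$, then inverting the generator of~$A^d$ gives the ring $\C[\ft\times\ff]\otimes\C[T^\vee]$, on which~$\varpi$ is smooth.
The common zero locus of all these generators has codimension two.
So it suffices to check the claim after inverting one of them, and for this we only need the degrees~$d$ with $|\chi(d)|>g$.

For $\chi(d)<-g$ there are no nonzero sections, so $\zz^d=\zz_T^d$.
For $\chi(d)>g$, the stack~$\V^d$ is a vector bundle over $\Jac^d\times B(T\times F)$, of rank $k\chi(d)$ by Riemann--Roch.
Restriction to the zero section maps~$\zz^d$ isomorphically onto the multiples of its Euler class.
This class is $\chi^{k\chi(d)}$ plus terms of positive degree on~$\Jac^d$, and the latter annihilate the point class.
In both ranges we conclude that $\Kc^d=A^d\cdot\omega$, by comparison with \eqref{eq:Ad}.
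Since $\sigma=\omega$, this is the claim.

\medskip

\noindent\textsl{Case 3: $G$ has semisimple rank one and $N=0$.}
By (C4) we have $M=M^\circ$, so~$\zz$ is a projective $A$-module by Proposition~\ref{prop:free}.
The schemes~$\Vf_k$ are smooth.
Let $\zeta\in\zz$ be the Gysin pushforward of~$1$ from the point given by the trivial bundle with its standard trivialisation, which is fixed by $G\times F$.
Integration over~$\Vf_k$ defines an $S$-linear map $\int\colon\zz\lra S$ with $\int\zeta=1$.
Both~$\zeta$ and~$\int$ are compatible with changing~$k$ and~$\mathcal U$.

The tangent space at our point is $H^1(\Sigma,\fg(-kx))\cong\fg^{\oplus(k+g-1)}$.
With $e:=\prod_\alpha\alpha$, the restriction of~$\zeta$ to the $T$-fixed locus is therefore $e^{k+g-1}\omega$.
Including the normalisation $e^{1-k}$, we find $\zeta=e^g\omega=\sigma$.
In particular, $\sigma$ is regular.

The divisor $\{e=0\}\subset M$ is reduced, since~$\varpi$ is smooth and~$e$ is a coordinate on $\ft/W$.
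The fibres of~$J$ over $\{e=0\}$ are products of the centre of~$G^\vee$ with the additive group.
So the centre permutes the components of this divisor transitively.
As~$\zeta$ is homogeneous for the $\pi_1(G)$-grading, it vanishes either along all components or along none.
In the first case~$\zeta$ would be divisible by~$e$ in the projective module~$\zz$, contradicting $\int\zeta=1$.
Hence~$\sigma$ generates~$\Kc$ generically along each component.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part~(i) was proved in Section~\ref{subsec:fg}.
By Proposition~\ref{prop:vacuum}, the line bundle~$\Lc$ is trivial on~$M^\circ$, whose complement in the smooth variety~$\Mreg$ has codimension at least two.
So~$\Lc$ is trivial, and \eqref{eq:L} gives part~(ii).
If~$M_m$ is smooth, then $M_m\subset\Mreg$ by flatness of $M\lra\ff$.
Part~(iii) now follows from part~(ii), since~$M_m$ is affine and the symplectic form identifies $\Omega|_{M_m}$ with $T_{M_m}$.
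\end{proof}

The section~$\sigma$ is homogeneous for both the cohomological degree and the topological type.
Hence the isomorphism in part~(ii) respects both gradings up to an overall shift, where~$\mathrm da$ has cohomological degree one less than~$a$.

\begin{remark}
\label{rem:ordinary}
Suppose that~$M_0$ is smooth, and let~$\V'$ be the stack \eqref{eq:V} without the quotient by~$F$.
Its ordinary compactly supported cohomology is computed by the spectral sequence
\[
\Tor^S\big(\zz,H^\bullet_{\mathrm c}(BG)\big)\;\Longrightarrow\;H^\bullet_{\mathrm c}(\V')\,,
\]
where $\C[\ff]$ acts on $H^\bullet_{\mathrm c}(BG)$ through $m=0$.
This exists because the constant sheaf generates the constructible derived category of $B(G\times F)$.
The module $H^\bullet_{\mathrm c}(BG)$ is the top local cohomology of $\C[\ft]^W$ at the origin, and~$\zz$ is flat over~$S$ along~$M_0$.
Therefore
\[
H^\bullet_{\mathrm c}(\V')\cong H^r_{\varpi^{-1}(0)}\Big(M_0,\big(\Ex T_{M_0}\big)^{\otimes g}\Big)\,,
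\]
which is the Rozansky--Witten state space with supports in the central fibre of the integrable system.
\end{remark}

\section{Examples}
\label{sec:examples}

In this section we apply Theorem~\ref{thm:main}(iii) to three classes of theories with smooth Coulomb branches.
We write $\zz_m(\Sigma):=\zz(\Sigma)\otimes_{\C[\ff]}\C_m$.
In all cases, $\zz_m(\Sigma)$ depends on the curve and its spin structure only through the genus.

\subsection{Free hypermultiplets}

For $G=(\C^\times)^n$ and $N=\C^n$ the Coulomb branch is $T^*\C^n$, with coordinates $x_i,\alpha_i$ given by the basic monopole operators \cite[Sect.\,4]{BFN}.
We obtain
\begin{equation}
\zz_0(\Sigma)\cong\C[x_1,\dots,x_n,\alpha_1,\dots,\alpha_n]\otimes\big(\Ex\C^{2n}\big)^{\otimes g}\,.
\end{equation}
This is the state space that the extended TQFT of \cite{BCR,BCFR} assigns to a surface of genus~$g$.

As a check, take $n=1$, let~$\Sigma$ be an elliptic curve with $K^{1/2}=\OO_\Sigma$, and consider bundles of degree zero.
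Only the trivial bundle has nonzero sections.
So the stack is the quotient by~$\C^\times$ of~$\Sigma$ with an affine line attached at one point, and the line creates a singularity.
Its equivariant cohomology with compact supports is the ideal of positive degree in $H^\bullet(\Sigma)[u]$, where~$u$ is the equivariant parameter.
This ideal is free over $\C[u]$ on generators of degrees $1,1,2,2$.
On the other side we have $u=x\alpha$, and the forms of topological type zero are free over $\C[u]$ on
\begin{equation}
1\,,\qquad\mathrm dx\,\mathrm d\alpha\,,\qquad x\,\mathrm d\alpha\,,\qquad\alpha\,\mathrm dx\,.
\end{equation}
These have degrees $0,0,1,1$, in agreement up to the overall shift.

\subsection{Monopole moduli spaces}

For $N=0$ the Coulomb branch is the regular centraliser~$J$, which for $G=\mathrm{SL}_2$ is the Atiyah--Hitchin manifold.
Theorem~\ref{thm:main} then identifies the homology of $\Bun_G(\Sigma)$ with the Rozansky--Witten state space of~$J$.
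Dually, the tautological generators of \cite{AB} are the three components of \eqref{eq:descendants} for $a\in\C[\ft]^W$.

More generally, consider an unframed quiver of type ADE with dimension vector~$v$, so that $G=\prod_i\mathrm{GL}_{v_i}$ and $N=\bigoplus_{i\to j}\Hom(\C^{v_i},\C^{v_j})$.
Then~$\V'$ is the stack of vector bundles~$E_i$ of ranks~$v_i$ with maps $E_i\lra E_j\otimes K^{1/2}$, which is singular in general.
By \cite[Thm.\,3.1]{BFN2}, $M_0$ is the space of based maps of degree~$v$ from $\mathbb P^1$ to the flag variety of the corresponding ADE group, i.\,e.\ the moduli space of monopoles of charge~$v$.
This space is smooth.
Hence Theorem~\ref{thm:main} and Remark~\ref{rem:ordinary} compute the cohomology of these stacks of quiver bundles, for all~$v$ and all curves, in terms of differential forms on monopole moduli spaces.

\subsection{Mirror symmetry}

Mirror symmetry in three dimensions exchanges Coulomb and Higgs branches, masses and Fayet--Iliopoulos parameters, and the A- and B-twists.
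Where the Higgs branch is smooth, the B-twisted theory is described by the Rozansky--Witten model on it.
Theorem~\ref{thm:main} thus turns every identification of a smooth Coulomb branch with the Higgs branch of the mirror into an isomorphism of state spaces in all genera.
Such identifications are provided by \cite{NT} for linear and circular quivers, and we spell out two self-mirror cases.

The theory $T[\mathrm{SU}(n)]$ is the linear quiver with ranks $1,2,\dots,n-1$ and $n$ flavours at the last node.
For generic~$m$, its Coulomb branch is a regular semisimple adjoint orbit $\mathbb O_m\cong\mathrm{SL}_n/(\C^\times)^{n-1}$, which is also its deformed Higgs branch.
Hence
\begin{equation}
\zz_m(\Sigma)\cong H^0\Big(\mathbb O_m,\big(\Ex T_{\mathbb O_m}\big)^{\otimes g}\Big)\,.
\end{equation}
In particular, the left-hand side carries an action of $\mathrm{SL}_n$, although the stack~$\V$ only exhibits its maximal torus, through the degrees of the bundles.

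For the ADHM theory we have $G=\mathrm{GL}_n$ and $N=\mathfrak{gl}_n\oplus\C^n$, so~$\V'$ classifies $K^{1/2}$-twisted Higgs bundles of rank~$n$ with a section.
For generic adjoint mass, the Coulomb branch is the Calogero--Moser space~$\mathcal C_n$, the smooth affine deformation of the Hilbert scheme of~$n$ points in~$\C^2$.
We conclude that
\begin{equation}
\zz_m(\Sigma)\cong H^0\Big(\mathcal C_n,\big(\Ex T_{\mathcal C_n}\big)^{\otimes g}\Big)
\end{equation}
for every rank~$n$ and every curve~$\Sigma$.

\begin{thebibliography}{BDGHK}

\bibitem[AB]{AB}
M.~Atiyah and R.~Bott, \textsl{The Yang--Mills equations over Riemann surfaces}, Philos.\ Trans.\ Roy.\ Soc.\ London A \textbf{308} (1983), 523--615.

\bibitem[BBBDN]{BBBDN}
C.~Beem, D.~Ben-Zvi, M.~Bullimore, T.~Dimofte, and A.~Neitzke, \textsl{Secondary products in supersymmetric field theory}, Ann.\ Henri Poincar\'e \textbf{21} (2020).

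\bibitem[Be]{Beh}
K.~Behrend, \textsl{Semi-stability of reductive group schemes over curves}, Math.\ Ann.\ \textbf{301} (1995), 281--305.

\bibitem[BZSV]{BZSV}
D.~Ben-Zvi, Y.~Sakellaridis, and A.~Venkatesh, \textsl{Relative Langlands duality}, arXiv:2409.04677.

\bibitem[BFM]{BFM}
R.~Bezrukavnikov, M.~Finkelberg, and I.~Mirkovi\'c, \textsl{Equivariant homology and $K$-theory of affine Grassmannians and Toda lattices}, Compos.\ Math.\ \textbf{141} (2005), 746--768.

\bibitem[BT]{BT}
T.\,M.~Botta and S.~Tamagni, \textsl{Quasimap critical cohomology, Coulomb branches, and quantum groups}, arXiv:2608.29400.

\bibitem[BFN1]{BFN}
A.~Braverman, M.~Finkelberg, and H.~Nakajima, \textsl{Towards a mathematical definition of Coulomb branches of 3-dimensional $\mathcal N=4$ gauge theories, II}, Adv.\ Theor.\ Math.\ Phys.\ \textbf{22} (2018), 1071--1147.

\bibitem[BFN2]{BFN2}
A.~Braverman, M.~Finkelberg, and H.~Nakajima, \textsl{Coulomb branches of 3d $\mathcal N=4$ quiver gauge theories and slices in the affine Grassmannian}, Adv.\ Theor.\ Math.\ Phys.\ \textbf{23} (2019), 75--166.

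\bibitem[BCFR]{BCFR}
I.~Brunner, N.~Carqueville, P.~Fragkos, and D.~Roggenkamp, \textsl{Truncated affine Rozansky--Witten models as extended defect TQFTs}, Comm.\ Math.\ Phys.\ \textbf{406} (2025), Paper No.~46.

\bibitem[BCR]{BCR}
I.~Brunner, N.~Carqueville, and D.~Roggenkamp, \textsl{Truncated affine Rozansky--Witten models as extended TQFTs}, arXiv:2201.03284.

\bibitem[BDGHK]{BDGHK}
M.~Bullimore, T.~Dimofte, D.~Gaiotto, J.~Hilburn, and H.-C.~Kim, \textsl{Vortices and Vermas}, Adv.\ Theor.\ Math.\ Phys.\ \textbf{22} (2018).

\bibitem[BFK]{BFK}
M.~Bullimore, A.~Ferrari, and H.~Kim, \textsl{Supersymmetric ground states of 3d $\mathcal N=4$ gauge theories on a Riemann surface}, SciPost Phys.\ \textbf{12} (2022).

\bibitem[FM]{FM}
W.~Fulton and R.~MacPherson, \textsl{Categorical framework for the study of singular spaces}, Mem.\ Amer.\ Math.\ Soc.\ \textbf{31} (1981), no.~243.

\bibitem[HKW]{HKW}
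J.~Hilburn, J.~Kamnitzer, and A.~Weekes, \textsl{BFN Springer theory}, Comm.\ Math.\ Phys.\ \textbf{402} (2023).

\bibitem[LW]{LW}
S.~Liu and Z.~Wang, \textsl{Higher period integrals and derivatives of $L$-functions}, preprint (2025).

\bibitem[MN]{MN}
A.~Marian and A.~Negu\c{t}, \textsl{The cohomology of the Quot scheme on a smooth curve as a Yangian representation}, preprint (2023).

\bibitem[MV]{MV}
I.~Mirkovi\'c and K.~Vilonen, \textsl{Geometric Langlands duality and representations of algebraic groups over commutative rings}, Ann.\ of Math.\ \textbf{166} (2007), 95--143.

\bibitem[Na]{Nak}
H.~Nakajima, \textsl{Towards a mathematical definition of Coulomb branches of 3-dimensional $\mathcal N=4$ gauge theories, I}, Adv.\ Theor.\ Math.\ Phys.\ \textbf{20} (2016), 595--669.

\bibitem[NT]{NT}
H.~Nakajima and Y.~Takayama, \textsl{Cherkis bow varieties and Coulomb branches of quiver gauge theories of affine type A}, Selecta Math.\ \textbf{23} (2017), 2553--2633.

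\bibitem[RR]{RR}
S.~Ramanan and A.~Ramanathan, \textsl{Some remarks on the instability flag}, T\^ohoku Math.\ J.\ \textbf{36} (1984), 269--291.

\bibitem[RW]{RW}
L.~Rozansky and E.~Witten, \textsl{Hyper-K\"ahler geometry and invariants of three-manifolds}, Selecta Math.\ \textbf{3} (1997), 401--458.

\bibitem[SaW]{SaW}
P.~Safronov and B.\,R.~Williams, \textsl{Batalin--Vilkovisky quantization and supersymmetric twists}, Comm.\ Math.\ Phys.\ \textbf{402} (2023), 35--77.

\bibitem[Sc]{Sch}
S.~Schieder, \textsl{The Harder--Narasimhan stratification of the moduli stack of $G$-bundles via Drinfeld's compactifications}, Selecta Math.\ \textbf{21} (2015), 763--831.

\bibitem[SeW]{SW}
N.~Seiberg and E.~Witten, \textsl{Gauge dynamics and compactification to three dimensions}, arXiv:hep-th/9607163.

\bibitem[Va]{Var}
Y.~Varshavsky, \textsl{Moduli spaces of principal $F$-bundles}, Selecta Math.\ \textbf{10} (2004), 131--166.

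\bibitem[YZ]{YZ}
Z.~Yun and X.~Zhu, \textsl{Integral homology of loop groups via Langlands dual groups}, Represent.\ Theory \textbf{15} (2011), 347--369.

\end{thebibliography}

\end{document}
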